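\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Definition,sibling=theorem]{definition}
\declaretheorem[name=Claim,sibling=theorem]{claim}
\declaretheorem[name=Question,sibling=theorem]{question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathbb{P}}
\let\le\leqslant
\let\ge\geqslant

\title{Transformations between colorings at Reed's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A recoloring sequence modifies a proper coloring one vertex at a time, keeping it proper. For graphs of maximum degree $\Delta$, Feghali, Johnson and Paulusma determined which $(\Delta+1)$-colorings can be transformed into each other. Their result is the reconfiguration analogue of Brooks' theorem. With fewer colors, the natural benchmark is the bound of Reed's conjecture, the average of $\Delta+1$ and of the clique number $\omega$.

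We prove that for $k\ge(\Delta+\omega)/2+o(\Delta)$, the $k$-colorings with no frozen vertex exist and can all be transformed into each other. In particular, one extra color is enough to go from any $k$-coloring to any other. The threshold is optimal up to $o(\Delta)$, for every value of the ratio $\omega/\Delta$. For $k\ge(3\Delta+\omega)/4+o(\Delta)$, we also obtain transformations of polynomial length.
\end{abstract}

\section{Introduction}

\subsection{Graph recoloring and frozen vertices}

All colorings in this paper are proper. The \emph{$k$-configuration graph} of a graph $G$ has the $k$-colorings of $G$ as its vertices, and two of them are adjacent when they differ on a single vertex of $G$. A path in this graph is a \emph{recoloring sequence}. A vertex $v$ of $G$ is \emph{frozen} in a $k$-coloring if its closed neighborhood contains all $k$ colors, so that $v$ cannot be recolored.

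Let $\Delta$ be the maximum degree of $G$ and $n$ its number of vertices. For $k\ge\Delta+2$ no vertex is frozen, and the configuration graph is connected with diameter at most $2n$~\cite{CCC}. For $k=\Delta+1$, and $G$ connected with $\Delta\ge3$, Feghali, Johnson and Paulusma~\cite{FJP} proved that all the colorings having a non-frozen vertex belong to one component. Bousquet, Feuilloley, Heinrich and Rabie~\cite{BFHR} showed that this component has linear diameter when $\Delta$ is fixed.

These results stop at the palette size of Brooks' theorem. Graphs without large cliques can be colored with far fewer colors, which raises the following question.

\begin{question}\label{q:main}
How far below $\Delta+1$ can the palette size go, while the colorings that are not blocked by frozen vertices remain in a single component?
\end{question}

For $k\le\Delta$, a few non-frozen vertices are no longer enough. Let $k\ge3$. Take $K_{k,k}$ minus a perfect matching, give color $i$ to both ends of the $i$-th removed edge, and attach a pendant vertex to every vertex. This graph is bipartite and has maximum degree $k$. Every vertex is within distance one of a non-frozen vertex, and yet only the pendant vertices can ever change color. We therefore use the following condition.

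\begin{definition}
A $k$-coloring is \emph{loose} if one of its $k$ color classes, possibly an empty one, contains no frozen vertex.
\end{definition}

Colorings with no frozen vertex are loose, and so are colorings that leave a color unused.

\subsection{Palette size as a function of the degree and the clique number}

Let $\omega$ be the clique number of $G$ and $\chi$ its chromatic number. Reed~\cite{Reed} conjectured that $\chi\le\lceil(\Delta+1+\omega)/2\rceil$. Our main theorem says that, asymptotically, this value is also the answer to Question~\ref{q:main}.

\begin{restatable}{theorem}{ThmMain}\label{thm:main}
For every $\eps>0$ there is $\Delta_0$ such that the following holds. Let $G$ be a graph with maximum degree $\Delta\ge\Delta_0$ and clique number $\omega$, and let
\[ k\ \ge\ \frac{\Delta+\omega}{2}+\eps\Delta . \]
Then $G$ has a $k$-coloring with no frozen vertex, and all the loose $k$-colorings of $G$ belong to the same component of the $k$-configuration graph.
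\end{restatable}

In particular, for these values of $k$, \emph{any} two $k$-colorings can be transformed into each other with the help of one extra color, in the sense of~\cite{BORSU}. The threshold cannot be lowered, even for graphs that have loose colorings.

\begin{restatable}{theorem}{ThmSharp}\label{thm:sharp}
For every $\rho\in[0,1)$ there are graphs with $\Delta\to\infty$ and $\omega/\Delta\to\rho$, and integers $k\ge(\Delta+\omega)/2-o(\Delta)$, such that two $(k-1)$-colorings belong to different components of the $k$-configuration graph.
\end{restatable}

The existence part of Theorem~\ref{thm:main} is the asymptotic form of Reed's conjecture. We have to prove it along the way, since the best published bound we know is $\chi\le\lceil0.881(\Delta+1)+0.119\omega\rceil$ for large $\Delta$~\cite{HJK}. The contribution of this paper is the statement about the configuration graph, which does not follow from an existence result. It relies on a stronger fact: two colorings that are close to each other can be improved by \emph{the same} sparse modification.

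\subsection{Length of the transformations}

The sequences given by the proof of Theorem~\ref{thm:main} may be exponentially long. With more colors we can control their length.

\begin{restatable}{theorem}{ThmShort}\label{thm:short}
For every $\eps>0$ there is $\Delta_0$ such that the following holds. Let $G$ be a graph with maximum degree $\Delta\ge\Delta_0$, and let
\[ k\ge\frac{\Delta+\chi}{2}+\eps\Delta \qquad\text{or}\qquad k\ge\frac{3\Delta+\omega}{4}+\eps\Delta . \]
Then any two loose $k$-colorings of $G$ are joined by a sequence of $O(\Delta^2n^2)$ recolorings.
\end{restatable}

We do not obtain the linear length or the locality that~\cite{BFHR} achieves for $\Delta+1$ colors, and we leave the following open.

\begin{question}
Under the assumptions of Theorem~\ref{thm:main}, is there always a transformation of polynomial length? Can the term $\eps\Delta$ be replaced by a constant?
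\end{question}

\subsection{Related work}

\paragraph{Reed's conjecture.}
Reed~\cite{Reed} proved that $\chi$ is at most a non-trivial convex combination of $\Delta+1$ and $\omega$. A shorter proof was given in~\cite{KR}, and the constant was improved in~\cite{BPP,DP,HJK}. The fractional version of the conjecture is a theorem of Molloy and Reed~\cite{MR}.

\paragraph{Kempe changes.}
Bonamy, Kaiser and Legrand-Duchesne proposed a version of Reed's conjecture for Kempe changes, which are more powerful than single vertex recolorings and apply to all colorings; see~\cite{DLLPT}. In that setting, a construction of~\cite{BHLN} shows that about $2\Delta/3$ colors can be necessary even when $\omega=o(\Delta)$. De~Meyer et al.~\cite{DLLPT} conjecture that $\lceil(2(\Delta+1)+\omega)/3\rceil$ colors suffice, and they reach Reed's bound plus one for odd-hole-free graphs. Theorem~\ref{thm:main} shows that for loose colorings the $2/3$ barrier disappears in all graphs. The two thresholds of Theorem~\ref{thm:short} appear in a result of Bonamy, Kaiser and Legrand-Duchesne on Kempe changes in odd-hole-free graphs, also reported in~\cite{DLLPT}.

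\paragraph{Origin of the tools.}
Our ladders extend those of~\cite{BFHR}. Passing colors along neighbors whose color is unique is a classical operation, used for instance in~\cite{CR}. Two observations come from the fractional proof in~\cite{MR}: few colors can appear twice in a neighborhood, and the vertices able to replace a given vertex in its class should form a clique. The sum of the colors was used as a potential, with a bound of a similar shape, in~\cite{HMT}. The argument of Section~\ref{sec:chain} is in the spirit of Newman's lemma on rewriting systems~\cite{Newman}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the definitions and the probabilistic tools. Section~\ref{sec:outline} states three propositions and derives Theorems~\ref{thm:main} and~\ref{thm:short} from them. The propositions are proved in Sections~\ref{sec:consequences} and~\ref{sec:improvement}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

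\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and partial colorings.}
Graphs are finite and simple, $N(v)$ is the set of neighbors of $v$, and $[q]=\{1,\dots,q\}$. A set of vertices is \emph{$s$-sparse} if every vertex of $G$ has at most $s$ neighbors in it. A \emph{partial $q$-coloring} $\varphi$ is a coloring of an induced subgraph of $G$ with colors in $[q]$. Its \emph{sum} is the sum of the colors of the colored vertices. Two partial colorings \emph{differ} at $v$ if they give it different colors, or if exactly one of them colors it.

\paragraph{Moves, ladders and lassos.}
Fix a partial $q$-coloring $\varphi$. A \emph{move} is a pair $(z,c)$, where $z$ is a vertex and $c\in[q]$ is a color that is not the color of $z$ and appears at most once in $N(z)$. The vertex $z$ is the \emph{tail} of the move. If a neighbor of $z$ has color $c$, it is the \emph{head} of the move. Otherwise the move has no head.

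\begin{definition}
A \emph{shift} is a sequence of moves $(z_0,c_0),\dots,(z_t,c_t)$ with distinct tails such that:
\begin{itemize}[nosep]
\item $z_{i+1}$ is the head of $(z_i,c_i)$ for every $i<t$;
\item $c_i\ne c_{i'}$ whenever $z_i$ and $z_{i'}$ are adjacent;
\item the last move has no head (the shift is a \emph{ladder}), or its head is some $z_j$ with $1\le j<t$ (the shift is a \emph{lasso}).
\end{itemize}
A shift is $s$-sparse if its set of tails is.
\end{definition}

For a shift $B$, let $\varphi+B$ be obtained by giving color $c_i$ to every $z_i$. Since every head is also a tail, $\varphi+B$ is proper. If $B$ is a lasso and $z_0$ is colored, then color $\varphi(z_j)$ gains one vertex, color $\varphi(z_0)$ loses one, and the sum changes by $\varphi(z_j)-\varphi(z_0)$.

\begin{definition}
Let $x$ be an uncolored vertex. An \emph{improvement} for $(\varphi,x)$ is either a ladder with $z_0=x$, or a lasso in which $z_0$ is colored and $\varphi(z_j)<\varphi(z_0)$.
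\end{definition}

So an improvement colors $x$, or keeps the same colored vertices and decreases the sum.

\begin{lemma}\label{lem:realize}
Let $\sigma$ be a $k$-coloring in which color $k$ is unused, let $q<k$, and let $\varphi$ be the restriction of $\sigma$ to the vertices with a color in $[q]$. Any shift for $\varphi$ can be applied to $\sigma$ with at most $n+1$ recolorings.
\end{lemma}
\begin{proof}
If the shift is a lasso, first recolor $z_j$ with $k$. Then, in both cases, give color $c_i$ to $z_i$ for $i=t,t-1,\dots,0$. When $z_i$ is treated, the head of its move, if any, has already left color $c_i$. The vertices that have already received $c_i$ are not adjacent to $z_i$.
\end{proof}

\paragraph{Probabilistic tools.}
We use the Chernoff bounds and the Lov\'asz Local Lemma; see~\cite{MU}. If $Y$ is a sum of independent random variables with values in $[0,b]$ and $\mathbb{E}Y=\mu$, then
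\[ \Prob(Y\ge t)\le2^{-t/b}\ \text{ for } t\ge6\mu, \qquad \Prob(Y\le\mu/2)\le e^{-\mu/(8b)} . \]
The Local Lemma concerns finitely many events determined by independent variables. Suppose that there are numbers $y_E\in(0,1)$ with $\Prob(E)\le y_E\prod_{E'}(1-y_{E'})$ for every event $E$, where the product is over the other events sharing a variable with $E$. Then with positive probability no event occurs. We need it in the following form.

\begin{lemma}\label{lem:lll}
Let $a,c>0$ and let $\Delta$ be large in terms of $a$ and $c$. Suppose that every event $E$ has an integer size $s(E)\ge1$, depends on at most $\Delta^as(E)$ variables, and has probability at most $\exp(-c\,s(E)\log^2\Delta)$. Suppose also that, for every $s$, each variable is involved in at most $\Delta^{as}$ events of size $s$. Then with positive probability no event occurs.
\end{lemma}
\begin{proof}
Let $y_E=\exp(-\frac c2s(E)\log^2\Delta)$. The sum of $y_{E'}$ over the events involving a given variable is at most $\Delta^{-a}/4$. Hence the sum over the events sharing a variable with $E$ is at most $s(E)/4$, and $\prod_{E'}(1-y_{E'})\ge e^{-s(E)/2}\ge y_E$. It remains to note that $\Prob(E)\le y_E^2$.
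\end{proof}

\section{Outline of the proofs}\label{sec:outline}

\paragraph{The building block.}
Theorems~\ref{thm:main} and~\ref{thm:short} both rest on the following statement. The forbidden sets $F(v)$ are what will allow us to treat two colorings at once.

\begin{restatable}{proposition}{PropImprove}\label{prop:improve}
Let $\eps\in(0,1/2]$ and let $\Delta$ be large in terms of $\eps$. Let $G$ have maximum degree at most $\Delta$ and clique number $\omega$, and let $(\Delta+\omega)/2+\eps\Delta\le q\le2\Delta$. Let $\varphi$ be a partial $q$-coloring and $x$ an uncolored vertex. For every vertex $v$, let $F(v)$ be a set of at most $\eps\Delta/4$ colors. Then there is a $2\Delta^{4/5}$-sparse improvement for $(\varphi,x)$ in which every move $(z,c)$ satisfies $c\notin F(z)$.
\end{restatable}

Here is the informal idea. Draw an arc from the tail to the head of every move. A vertex that sees all the colors has about $2q-\Delta>\omega$ out-neighbors. So in a terminal strong component, some vertex has more than $\omega$ in-neighbors, and two of them are not adjacent. These two vertices can take the same color, which is how a lasso closes.

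The difficulty is that a long path may give the same color to two adjacent vertices. We solve this by building a sparse random network of short walks, the \emph{skeleton}, in which no path has this defect. We then show that the degree count is still valid around the skeleton.

\paragraph{First step.}
From a loose coloring, repeated improvements free many colors.

\begin{restatable}{proposition}{PropReduce}\label{prop:reduce}
For every $\eps\in(0,1/2]$ there is a constant $c_\eps$ such that the following holds. Let $G$ have maximum degree at most $\Delta$ and clique number $\omega$. Every loose $k$-coloring of $G$ can be transformed, with $O((\Delta+1)n^2)$ recolorings, into a coloring whose colors are all at most $(\Delta+\omega)/2+\eps\Delta+c_\eps$.
\end{restatable}

\paragraph{Second step.}
Any two colorings with few colors are linked by sparse changes, which the freed colors will allow us to perform.

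\begin{restatable}{proposition}{PropChain}\label{prop:chain}
Let $\eps,\Delta,G$ and $q$ be as in Proposition~\ref{prop:improve}, and let $s=\lfloor\eps\Delta/8\rfloor$. Any two $q$-colorings of $G$ are joined by a sequence of $q$-colorings in which consecutive colorings differ on an $s$-sparse set.
\end{restatable}

We can now derive the two theorems. In both proofs we may assume that $\eps\le1/2$.

\ThmMain*
\begin{proof}
Let $q=\lceil(\Delta+\omega)/2+\eps\Delta/2\rceil$ and $s=\lfloor\eps\Delta/16\rfloor$. For large $\Delta$ we have $q\le2\Delta$ and $q+s+1\le k$. By Proposition~\ref{prop:reduce} with $\eps/4$, every loose coloring can be transformed into a $q$-coloring. This applies in particular to a greedy coloring seen as a $(\Delta+2)$-coloring. So $G$ has a $q$-coloring, and as a $k$-coloring it has no frozen vertex.

It remains to connect any two $q$-colorings. By Proposition~\ref{prop:chain} with $\eps/2$, we may assume that they differ on an $s$-sparse set $Z$. The graph $G[Z]$ has maximum degree at most $s$, so we can recolor its vertices greedily with the colors $q+1,\dots,q+s+1$. We then give each vertex of $Z$ its target color.
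\end{proof}

\ThmShort*
\begin{proof}
By Theorem~\ref{thm:main}, $\chi\le(\Delta+\omega)/2+\eps\Delta$ for large $\Delta$. So the second condition implies the first one with $\eps/2$ in place of $\eps$, and we only consider the first.

Let $\eta$ be a $\chi$-coloring of minimum sum, with classes $I_1,\dots,I_\chi$, and let $G_j=G-(I_1\cup\dots\cup I_j)$. By minimality, every vertex of $G_j$ has a neighbor in each of $I_1,\dots,I_j$. Hence, for $j<\chi$, the graph $G_j$ has maximum degree at most $\Delta-j$ and clique number at most $\chi-j$.

We transform any loose coloring into $\eta$ in $\chi$ stages. After $j$ stages, the class of color $i$ is $I_i$ for every $i\le j$, and the coloring of $G_j$ is loose for the palette $\{j+1,\dots,k\}$. For the next stage, apply Proposition~\ref{prop:reduce} with $\eps/2$ to $G_j$ and this palette. The number of colors used on $G_j$ becomes at most
\[ \frac{\Delta+\chi}{2}-j+\frac{\eps\Delta}{2}+c_{\eps/2}\ \le\ k-j-2 . \]
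So two colors of the palette are unused. After moving one class if needed, one of them is $j+1$. We give this color to $I_{j+1}$, and the other color remains unused. There are at most $\Delta+1$ stages, each with $O(\Delta n^2)$ recolorings.
\end{proof}

\section{Improvements and consequences}\label{sec:consequences}

In this section we assume Proposition~\ref{prop:improve}.

\subsection{Freeing colors}

\PropReduce*
\begin{proof}
A color class is an independent set, so a class with no frozen vertex can be emptied by recoloring each of its vertices once. Moving class $k$ to the emptied color, we may assume that color $k$ is unused. Next, recolor into $[\Delta+1]$ every vertex with a larger color. If $\Delta$ is too small for Proposition~\ref{prop:improve}, we are done by choosing $c_\eps$ large enough.

Otherwise, let $q+1$ be the largest color in use, so that $q\le\Delta$. As long as $q\ge(\Delta+\omega)/2+\eps\Delta$, regard the vertices of color $q+1$ as uncolored, and let $x$ be one of them. Proposition~\ref{prop:improve}, with all the sets $F(v)$ empty, gives an improvement. We apply it using Lemma~\ref{lem:realize}. Whether it is a ladder or a lasso, the sum of the colors of all the vertices of $G$ decreases. So the process stops after at most $(\Delta+1)n$ improvements, each of which takes at most $n+1$ recolorings.
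\end{proof}

\subsection{Improving a whole sequence of colorings}\label{sec:chain}

Let $\eps,\Delta,G,q,s$ be as in Proposition~\ref{prop:chain}. Two partial $q$-colorings are \emph{close} if they differ on an $s$-sparse set. A \emph{chain} is a sequence of partial $q$-colorings in which consecutive terms are close.

\begin{lemma}[Common improvement]\label{lem:common}
Let $\varphi$ and $\varphi'$ be close, and let $x$ be uncolored in at least one of them. There is a way to assign colors to an $(s/2)$-sparse set of vertices such that, writing $B$ for this assignment:
\begin{enumerate}[label=(\roman*),nosep]
\item $\varphi+B$ and $\varphi'+B$ are close partial $q$-colorings;
\item apart from $x$, the assignment only concerns vertices colored in both $\varphi$ and $\varphi'$;
\item either $B$ colors $x$, or it decreases the sums of both $\varphi$ and $\varphi'$.
\end{enumerate}
\end{lemma}
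\begin{proof}
Let $Z$ be the set on which $\varphi$ and $\varphi'$ differ, and let $\psi$ be their common restriction outside $Z$. The vertex $x$ is uncolored in $\psi$. Let $F(v)$ be the set of colors that appear on $N(v)\cap Z$ in $\varphi$ or in $\varphi'$. Then $|F(v)|\le2s\le\eps\Delta/4$. Let $B$ be the improvement for $(\psi,x)$ given by Proposition~\ref{prop:improve}. It is $(s/2)$-sparse since $\Delta$ is large, and it satisfies (ii) and (iii).

The coloring $\psi+B$ is proper, and no tail $z$ of $B$ receives a color that appears on $N(z)\cap Z$. So $\varphi+B$ and $\varphi'+B$ are proper. They agree outside $Z$, hence they are close.
\end{proof}

\PropChain*
\begin{proof}
We show by induction on $|U|$ that, for every $U\subseteq V(G)$, any two $q$-colorings of $G[U]$ are joined by a chain of $q$-colorings of $G[U]$. Sparsity always refers to the whole graph $G$. The case $U=\emptyset$ is trivial.

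Let $x\in U$, and let $\alpha,\beta$ be $q$-colorings of $G[U]$. We consider chains whose terms are $q$-colorings of $G[U]$ or of $G[U\setminus\{x\}]$. The \emph{rank} of a term is $0$ if it colors $x$, and one plus its sum otherwise. Each of $\alpha$ and $\beta$ is close to its restriction to $U\setminus\{x\}$, so by induction there is such a chain
\[ \alpha=\varphi_0,\ \varphi_1,\ \dots,\ \varphi_T=\beta . \]
Choose it so that the maximum rank $M$ of its terms is as small as possible, and suppose that $M>0$.

For $0\le i<T$, let $B_i$ be empty if both $\varphi_i$ and $\varphi_{i+1}$ color $x$. Otherwise let $B_i$ be given by Lemma~\ref{lem:common} for this pair. Consider the sequence
\[ \varphi_0,\ \ \varphi_0+B_0,\ \ \varphi_1+B_0,\ \ \varphi_1+B_1,\ \ \varphi_2+B_1,\ \ \dots,\ \ \varphi_T+B_{T-1},\ \ \varphi_T . \]
The terms $\varphi_i+B_i$ and $\varphi_{i+1}+B_i$ are close by the choice of $B_i$. Any other two consecutive terms differ inside a union of at most two $(s/2)$-sparse sets. So this sequence is a chain from $\alpha$ to $\beta$.

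If $\varphi_i$ has rank $0$, so do the terms derived from it. If $\varphi_i$ has positive rank, then $0<i<T$, and both $B_{i-1}$ and $B_i$ come from Lemma~\ref{lem:common}. By (iii), both terms derived from $\varphi_i$ have smaller rank than $\varphi_i$. Hence the new chain has maximum rank less than $M$, a contradiction. So $M=0$, and all the terms are colorings of $G[U]$.
\end{proof}

\section{Finding a sparse improvement}\label{sec:improvement}

This section proves Proposition~\ref{prop:improve}, and we use the notation of its statement. We fix the following constants, which depend only on $\eps$:
\[ \theta=1-\frac\eps5,\qquad C=\frac{500}{\eps^2},\qquad \Lambda=8\Big(\frac{5C}{\eps}+1\Big),\qquad \Gamma=\Lambda^{10/\eps},\qquad \gamma=\frac1{2\Gamma}, \]
and an integer $L\ge2$ such that $\Gamma C\theta^L\le1/16$. The constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\eps$, and $o(1)$ refers to $\Delta\to\infty$. We also set
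\[ h=\lfloor\eps\Delta/4\rfloor,\qquad d=\omega+h,\qquad p=\Delta^{-1/4},\qquad K=\lceil\log^2\Delta\rceil . \]
For large $\Delta$ we have $\Delta/h\le5/\eps$ and, as $\omega\le\Delta+1$, also $\omega/d\le\theta$.

From now on, we only consider moves $(z,c)$ such that $c\notin F(z)$ and $z$ is colored or equal to $x$. It is convenient to write $\varphi(x)=q+1$, although $x$ remains uncolored and is never a head.

\subsection{Hubs and random walks}

A vertex is \emph{free} if it has at least $h$ moves without a head.

\begin{lemma}\label{lem:outdegree}
If $z$ is colored or equal to $x$, and $z$ is not free, then it has at least $d+2h$ moves with a head.
\end{lemma}
\begin{proof}
At least $q-h-1$ colors of $[q]$ are outside $F(z)\cup\{\varphi(z)\}$. Suppose that $m$ of them do not appear in $N(z)$ and that $u$ of them appear once. The others appear at least twice, so $u+2(q-h-1-m-u)\le\Delta$. Since $2q-\Delta\ge\omega+8h$, this gives $u+2m\ge\omega+6h-2$. As $m\le h-1$, we get $u\ge\omega+4h\ge d+2h$.
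\end{proof}

For such a vertex $z$, sort its moves with a head by color. The first $d$ are \emph{low} and the last $h$ are \emph{high}. Let $\tau(z)$ be the largest color of a low move of $z$. By Lemma~\ref{lem:outdegree}, every high move of $z$ has a color larger than $\tau(z)+h$.

\begin{lemma}\label{lem:hubs}
There is a set $X$, consisting of $x$ and of some colored vertices, with the following properties. Call \emph{exit} a high move whose head is in $X$.
\begin{enumerate}[label=(H\arabic*),nosep]
\item Every vertex of $G$ has at most $7p\Delta$ neighbors in $X$.
\item Every vertex that has high moves has at least $ph/2$ exits.
\item For adjacent $z,z'$, there are at most $6p^2\Delta$ colors $c$ such that $(z,c)$ and $(z',c)$ are exits with different heads.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each colored vertex in $X$ independently with probability $p$, and add $x$. Leaving $x$ aside, each of the three quantities is a sum of independent indicators. In (H3), this is because different colors involve different heads. The means are respectively at most $p\Delta$, equal to $ph$, and at most $p^2\Delta=\sqrt\Delta$. So each condition fails with probability $\exp(-\Omega(\sqrt\Delta))$. Each depends on at most two neighborhoods, and Lemma~\ref{lem:lll} applies with all sizes equal to one.
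\end{proof}

We fix such a set $X$ and call its elements \emph{hubs}. For a hub $v$, the \emph{random walk} $W_v$ is the following random sequence of moves. It starts at $v_0=v$, and at a vertex $v_i$ it applies the first possible rule.
\begin{enumerate}[nosep]
\item If $v_i$ is free, choose uniformly one of its moves without a head, and stop. The walk is \emph{absorbed}.
\item If $i<L$ and $\tau(v_i)<\varphi(v_0)$, choose uniformly a low move of $v_i$, and continue from its head $v_{i+1}$.
\item Otherwise, choose uniformly an exit of $v_i$, and stop. The walk \emph{ends} at the head of this exit.
\end{enumerate}
A \emph{walk from $v$} is a possible outcome of $W_v$. If its tails are $v_0,\dots,v_\ell$, then $v_1,\dots,v_\ell$ are its \emph{inner} vertices. We record two consequences of the rules.
\begin{enumerate}[label=(W\arabic*),nosep]
\item Every inner vertex has a color smaller than $\varphi(v_0)$.
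\item If the walk ends at $r$ and $\ell<L$, then $\varphi(r)>\varphi(v_0)+h$.
\end{enumerate}

A walk is \emph{regular} if no inner vertex is a hub, and the colors of its moves are distinct and different from $\varphi(v_0)$. Two moves \emph{clash} if they have the same color and adjacent tails, and do not have a common head. Two walks are \emph{compatible} if they have no common inner vertex and no move of one clashes with a move of the other.

\begin{lemma}\label{lem:estimates}
For every hub $v$ and every vertex $z$ of $G$:
\begin{enumerate}[label=(\alph*),nosep]
\item $W_v$ is regular with probability $1-o(1)$;
\item $W_v$ is incompatible with any given walk with probability $O(1/(p\Delta))$;
\item the sum over all hubs $u$ of the expected number of moves of $W_u$ with tail in $N(z)$ is $O(p\Delta)$;
\item $\sum_{u\in X\setminus\{v\}}\Prob(W_v\text{ and }W_u\text{ are incompatible})=O(p)$, the walks being independent.
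\end{enumerate}
\end{lemma}
\begin{proof}
Given the past, a move takes any given color with probability at most $2/(ph)$, and at most $1/h$ if it is not an exit. The head of a low move is a hub with probability at most $7p\Delta/d$. This gives (a). It also gives (b), because two incompatible walks have two moves of the same color.

Let $y$ be a vertex and $1\le i\le L$. At most $7p\Delta\cdot\Delta^{i-1}$ sequences $v_0,\dots,v_i=y$ start at a hub and follow edges of $G$. So
\begin{equation}\label{eq:usage}
\sum_{u\in X}\Prob(y\text{ is the $i$-th inner vertex of }W_u)\le7p(\Delta/d)^i=O(p).
\end{equation}
Summing over $y\in N(z)$ and using (H1) for the starting vertices gives (c).

For (d), the common inner vertices contribute $O(p)$ by~\eqref{eq:usage}. Now consider a move of $W_v$ and a move of $W_u$, and condition on the two walks up to these moves. They can only clash if their tails are adjacent. If one of them is not an exit, they clash with probability at most $1/h$. If both are exits, they clash with probability at most $6p^2\Delta/(ph/2)^2$, by (H2) and (H3). Both bounds are $O(1/\Delta)$. By (c), the clashes contribute $O(p\Delta)\cdot O(1/\Delta)=O(p)$.
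\end{proof}

\subsection{Skeleton lemma}

Suppose that every hub has been given $K$ walks starting from it, its \emph{candidates}. A walk from $v$, candidate or not, is \emph{safe} if it is regular and compatible with all the candidates of all the other hubs. A \emph{link} is a safe candidate. The \emph{skeleton} is the directed graph on $X$ with an arc from $v$ to $r$ whenever a link from $v$ ends at $r$.

A non-empty set $S$ of hubs is \emph{leaky} if
\[ \sum_{v\in S}\Prob(W_v\text{ does not end in }S)\ \ge\ \gamma|S| , \]
where an absorbed walk does not end in $S$. This notion does not depend on the candidates.

\begin{lemma}\label{lem:skeleton}
The candidates can be chosen so that:
\begin{enumerate}[label=(S\arabic*),nosep]
\item for every hub $v$, the random walk $W_v$ is safe with probability at least $3/4$;
\item the set of all the tails of all the candidates is $\Delta^{4/5}$-sparse;
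\item for every leaky strong component $S$ of the skeleton, some link starts in $S$ and does not end in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the candidates of each hub $v$ as independent copies of $W_v$, independently for all hubs. We consider three kinds of bad events.

For a hub $v$, let $\beta_v$ be the probability, given the candidates of the other hubs, that a fresh copy of $W_v$ is not safe. Let $A_v$ be the event that $\beta_v>\gamma/24$ or that more than $\gamma K/4$ candidates of $v$ are not safe. By Lemma~\ref{lem:estimates}(a),
\[ \beta_v\le o(1)+\sum_{Q}\Prob(W_v\text{ is incompatible with }Q\mid Q), \]
where $Q$ ranges over the candidates of the other hubs. The terms of the sum are independent. By (b), each is $O(1/(p\Delta))$, and by (d), the sum has mean $O(Kp)=o(1)$. So $\Prob(\beta_v>\gamma/24)\le\exp(-\Omega(p\Delta))$. Given the candidates of the other hubs, those of $v$ are unsafe independently with probability $\beta_v$. A second application of the Chernoff bound gives $\Prob(A_v)\le\exp(-\Omega(K))$.

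For a vertex $z$, let $A'_z$ be the event that more than $\Delta^{4/5}$ moves of candidates have their tail in $N(z)$. Each candidate contributes at most $L+1$ such moves, and by (c) their expected total number is $O(Kp\Delta)=o(\Delta^{4/5})$. So $\Prob(A'_z)\le\exp(-\Omega(\Delta^{4/5}))$.

Let $H$ be the graph on $X$ in which two hubs are adjacent when their distance in $G$ is at most $L+1$. For a leaky set $S$ such that $H[S]$ is connected, let $A''_S$ be the event that at most $\gamma K|S|/2$ candidates start in $S$ and do not end in $S$. Then $\Prob(A''_S)\le\exp(-\gamma K|S|/8)$.

We apply Lemma~\ref{lem:lll}, with one variable per hub. The events $A_v$ and $A'_z$ have size one, and only depend on hubs within distance $2L+1$ of $v$ or $z$. The event $A''_S$ has size $|S|$ and only depends on the hubs of $S$. As $H$ has maximum degree at most $\Delta^{L+2}$, each hub belongs to at most $(e\Delta^{L+2})^s$ connected sets of size $s$. So we can avoid all the bad events.

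Then (S1) and (S2) hold. A strong component $S$ of the skeleton is connected in $H$. If it is leaky, more than $\gamma K|S|/2$ of its candidates do not end in $S$, while at most $\gamma K|S|/4$ of its candidates are unsafe. This gives (S3).
\end{proof}

We fix such a choice of candidates. From now on we assume, for a contradiction, that
\begin{equation}\label{eq:assume}
\text{there is no $2\Delta^{4/5}$-sparse improvement for $(\varphi,x)$.}
\end{equation}

\subsection{Merging lemma}

In this subsection and the next one, $S$ is a strong component of the skeleton with $x\notin S$. A walk is \emph{good} if it is safe, starts in $S$ and ends in $S$. We describe it by the sequence $(v_0,\dots,v_\ell,r)$ of its tails followed by its end. By regularity, these vertices have distinct colors.

\begin{lemma}\label{lem:merge}
Let $W=(v_0,\dots,v_\ell,r)$ and $W'=(v'_0,\dots,v'_\ell,r)$ be good walks with $v_\ell=v'_\ell$. Let $0\le j<\ell$ be such that $v_j\ne v'_j$, and $\varphi(v_i)=\varphi(v'_i)$ for $j<i\le\ell$. Assume that $j=0$, or that the sets $\{\varphi(v_0),\dots,\varphi(v_j)\}$ and $\{\varphi(v'_0),\dots,\varphi(v'_j)\}$ are disjoint. Then $v_j$ and $v'_j$ are adjacent.
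\end{lemma}
\begin{proof}
Suppose that they are not. In both cases of the statement, $v_0\ne v'_0$. The assumptions and the regularity of the walks also give the following:
\begin{equation}\label{eq:levels}
\parbox{0.85\textwidth}{if a move of $W$ and a move of $W'$ have the same color, then their tails are $v_{i}$ and $v'_{i}$ for a same index $i\ge j$.}
\end{equation}
Let $m$ be the smallest index larger than $j$ with $v_m=v'_m$. So $m\le\ell$.

As $S$ is strongly connected, the skeleton contains a path from $r$ to $\{v_0,v'_0\}$, and we take a shortest one. By symmetry, we may assume that it ends at $v'_0$, and so it avoids $v_0$. Choose a link for each of its arcs. These links start at distinct hubs, other than $v_0$ and $v'_0$. So they are compatible with each other, with $W$, and with $W'$. Together with $W'$, they form a cycle of moves with distinct tails, which passes through $v_m$.

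The vertices $v_0,\dots,v_{m-1}$ are not on this cycle. Indeed, $v_0$ is a hub, and it differs from the hubs of the cycle. An inner vertex $v_i$ with $i<m$ is not a hub, and it is not an inner vertex of one of the chosen links. If it were an inner vertex of $W'$, then applying~\eqref{eq:levels} to the two moves with head $v_i$ would give $i>j$ and $v_i=v'_i$. This contradicts the choice of $m$.

Let $B$ consist of the moves of $W$ from $v_0$ to $v_m$, followed by the moves of the cycle, starting from $v_m$. We check that two moves of $B$ with the same color have non-adjacent tails.
\begin{itemize}[nosep]
\item They do not come from the same walk, by regularity.
\item Suppose that one of them comes from a link. The only two moves of $B$ with a common head are the moves of $v_{m-1}$ and $v'_{m-1}$, which come from $W$ and $W'$. So our two moves have different heads, and compatibility shows that their tails are not adjacent.
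\item Suppose that they come from $W$ and $W'$. By~\eqref{eq:levels}, their tails are $v_i$ and $v'_i$ with $i\ge j$. If $i=j$, they are not adjacent by assumption. If $i>j$, they have the same color in $\varphi$, so they are not adjacent either.
\end{itemize}
Thus $B$ is a lasso. It is an improvement, because $\varphi(v_m)<\varphi(v_0)$ by (W1). All its tails except at most $2(L+1)$ are tails of candidates. By (S2), it is $2\Delta^{4/5}$-sparse, which contradicts~\eqref{eq:assume}.
\end{proof}

\subsection{Strong components are leaky}

For $r\in S$ and $0\le\ell\le L$, let $\mu_\ell(r)$ be the sum over $v\in S$ of the probability that $W_v$ is good, has $\ell$ inner vertices, and ends at $r$.

\begin{lemma}\label{lem:mass}
We have $\mu_\ell(r)\le C\theta^\ell+o(1)$, uniformly in $S$, $r$ and $\ell$.
\end{lemma}
\begin{proof}
Each walk counted in $\mu_\ell(r)$ has probability at most $2/(ph\,d^\ell)$. By (H1), we get $\mu_0(r)\le14\Delta/h\le C$. Now fix $\ell\ge1$ and $r$. In the rest of the proof, all the walks are good, have $\ell$ inner vertices, and end at $r$.

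\begin{claim}\label{cl:starts}
Fix $v_\ell$ and the colors of $v_1,\dots,v_\ell$. There are at most $8p\Delta$ corresponding walks, and their starting vertices have distinct colors.
\end{claim}
\begin{proof}
A move is determined by its tail and its color, so these walks have distinct starting vertices. By Lemma~\ref{lem:merge} with $j=0$, the starting vertices form a clique of hubs. By (H1), such a clique has at most $7p\Delta+1$ vertices.
\end{proof}

Let $1\le j<\ell$. A walk $(v_0,\dots,v_\ell,r)$ is \emph{robust at $j$} if, for every set $D$ of at most $L$ colors, there is a walk $(u_0,\dots,u_{j-1},v_j,\dots,v_\ell,r)$ such that none of $u_0,\dots,u_{j-1}$ has a color in $D$. It is \emph{robust} if it is robust at every such $j$.

\begin{claim}\label{cl:fragile}
The number of walks that are not robust is $O(\Delta^\ell)$.
\end{claim}
\begin{proof}
Fix $j$. Whether a walk is robust at $j$ only depends on $(v_j,\dots,v_\ell)$, and there are at most $\Delta^{\ell-j+1}$ choices for this sequence. Fix one for which robustness fails, as witnessed by a set $D$. Every walk extending it has a color of $D$ on one of its first $j$ vertices.

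We count these walks by the colors of $v_1,\dots,v_{j-1}$, using Claim~\ref{cl:starts}. At most $Lq^{j-1}$ of them have $\varphi(v_0)\in D$. At most $(j-1)Lq^{j-2}\cdot8p\Delta$ of them have $\varphi(v_i)\in D$ for some $1\le i<j$. As $q\le2\Delta$, the total is $O(\Delta^{j-1})$, and the claim follows.
\end{proof}

\begin{claim}\label{cl:branching}
Fix $1\le j<\ell$, the vertex $v_\ell$, and the colors of $v_{j+1},\dots,v_\ell$. Among the corresponding robust walks, $\varphi(v_j)$ takes at most $\omega$ values.
\end{claim}
\begin{proof}
Choose one robust walk for each value, and let $W,W'$ be two of the chosen walks. By robustness, we can change the first $j$ vertices of $W$ so that they avoid the color $\varphi(v'_j)$. We can then change the first $j$ vertices of $W'$ so that they avoid the $j+1\le L$ colors of the first $j+1$ vertices of the new walk $W$. These changes do not affect $v_j$ and $v'_j$, and the two resulting good walks satisfy the assumptions of Lemma~\ref{lem:merge}. So $v_j$ and $v'_j$ are adjacent. Hence the vertices of index $j$ of the chosen walks form a clique.
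\end{proof}

To count the robust walks, choose $v_\ell\in N(r)$, then the colors of $v_{\ell-1},\dots,v_1$ in this order, and finally the starting vertex. By Claims~\ref{cl:branching} and~\ref{cl:starts}, there are at most $\Delta\cdot\omega^{\ell-1}\cdot8p\Delta$ robust walks. Together with Claim~\ref{cl:fragile}, this gives
\[ \mu_\ell(r)\le\frac{16\Delta^2}{hd}\Big(\frac\omega d\Big)^{\ell-1}+O\Big(\frac1{p\Delta}\Big)\le\frac{400}{\eps^2}\,\theta^{\ell-1}+o(1)\le C\theta^\ell+o(1). \qedhere \]
\end{proof}

Lemma~\ref{lem:mass} shows that walks of full length carry little mass into each hub. Shorter walks may carry more, but they end at a much larger color. We use weights to combine these two facts.

\begin{lemma}\label{lem:leaky}
The set $S$ is leaky.
\end{lemma}
\begin{proof}
Give each $v\in S$ the weight $w(v)=\Lambda^{\varphi(v)/h}$, and let $w(S)$ be the total weight. As $q/h\le10/\eps$, the ratio of any two weights is at most $\Gamma$. By (W2), if a walk from $v$ with fewer than $L$ inner vertices ends at $r$, then $w(v)\le w(r)/\Lambda$.

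By Lemma~\ref{lem:mass} and the choice of the constants, for every $r\in S$ we have
\[ \sum_{\ell<L}\mu_\ell(r)\le\frac{5C}{\eps}+o(1)\le\frac\Lambda8 \qquad\text{and}\qquad \Gamma\mu_L(r)\le\frac1{16}+o(1)\le\frac18 . \]
Grouping the good walks by their end, we get
\[ \sum_{v\in S}w(v)\,\Prob(W_v\text{ is good})\le\sum_{r\in S}w(r)\Big(\frac1\Lambda\sum_{\ell<L}\mu_\ell(r)+\Gamma\mu_L(r)\Big)\le\frac{w(S)}4 . \]
A walk from $S$ that ends in $S$ is good or unsafe. So, by (S1),
\[ \sum_{v\in S}w(v)\,\Prob(W_v\text{ does not end in }S)\ge\frac{w(S)}2 . \]
Dividing by the largest weight shows that the unweighted sum is at least $|S|/(2\Gamma)=\gamma|S|$.
\end{proof}

\subsection{Finishing the proof of Proposition~\ref{prop:improve}}

\PropImprove*
\begin{proof}
Assume~\eqref{eq:assume}. Let $S$ be a strong component of the skeleton that can be reached from $x$ and that no arc leaves. If $x\in S$, then $S=\{x\}$ and $S$ is leaky, because no walk ends at $x$. Otherwise $S$ is leaky by Lemma~\ref{lem:leaky}. By (S3), some link starts at a hub $u\in S$ and does not end in $S$. As no arc leaves $S$, this link is absorbed.

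Take a shortest path from $x$ to $u$ in the skeleton, choose a link for each of its arcs, and append the absorbed link. These links start at distinct hubs, so they are regular and pairwise compatible. Their moves therefore have distinct tails, and no two of them have a common head. By regularity and compatibility, adjacent tails receive different colors. So these moves form a ladder starting at $x$. It is $\Delta^{4/5}$-sparse by (S2), which contradicts~\eqref{eq:assume}.
\end{proof}

\section{Optimality of the threshold}\label{sec:sharp}

Let $R$ be the graph on $[3]\times[3]$ in which two vertices are adjacent when they differ in both coordinates. Every independent set of $R$ is contained in a row or in a column.

\begin{lemma}\label{lem:grid}
Every recoloring sequence from the coloring of $R$ by rows to its coloring by columns contains a coloring with at least five non-empty classes.
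\end{lemma}
\begin{proof}
Call a class \emph{horizontal} if it contains two vertices of the same row. The number of horizontal classes goes from $3$ to $0$. It can only decrease by one at a time, when a horizontal class of size two loses a vertex. So some coloring of the sequence has exactly two horizontal classes and a class of size one.

If this coloring had at most four non-empty classes, their sizes would be $3,3,2,1$. The two classes of size three would be two rows or two columns, and the class of size two would be inside the third one. The number of horizontal classes would then be $3$ or $0$, a contradiction.
\end{proof}

\ThmSharp*
\begin{proof}
Erd\H{o}s~\cite{Erdos} proved that there are triangle-free graphs on $m$ vertices with independence number $o(m)$. Let $H$ be the complement of such a graph. Then $\omega(H)=o(m)$ and $\chi(H)\ge m/2$. Let $a=\lfloor\rho m/(1-\rho)\rfloor$, and let $G$ be the complete join of $K_a$, $H$ and $R$. We have $\Delta=a+m+O(1)$ and $\omega=a+o(m)$, so $\omega/\Delta\to\rho$. Let
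\[ k=a+\chi(H)+4\ \ge\ a+\frac m2\ \ge\ \frac{\Delta+\omega}2-o(\Delta). \]
Color $K_a$ and $H$ optimally, and color $R$ either by rows or by columns. This gives two $(k-1)$-colorings of $G$. In every $k$-coloring of $G$, at least $a+\chi(H)$ colors are used outside $R$, and none of them appears in $R$. So $R$ uses at most four colors. By Lemma~\ref{lem:grid}, the two colorings belong to different components of the $k$-configuration graph.
\end{proof}

\end{document}
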